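\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\H}{{\mathbb H}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{Hard disks of every radius crystallize in the hyperbolic plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A crystal is an equilibrium state with less symmetry than the interaction which produces it. In lattice models much of the order is put in by hand. For particles which move freely in a homogeneous space the lattice itself has to come out of the interaction, and it is an old problem to show that this happens in a natural system.

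The simplest candidate is the gas of hard disks, whose only interaction is that they may not overlap. In the Euclidean plane it never crystallizes in this sense: Richthammer \cite{Ri} proved that all its Gibbs measures are translation invariant. We show that in the hyperbolic plane $\H$ it does, whatever the size of the disks. Equivalently, for unit disks an arbitrarily small constant negative curvature is enough.

Let $G=\mathrm{PSL}_2(\R)$ and fix $r>0$. A \emph{packing} of radius $r$ is a set $P\subset\H$ of centers at mutual distances at least $2r$. The packings form a compact metrizable space $\Omega$ under local convergence. A probability measure on $\Omega$ is a \emph{Gibbs measure} at activity $\lambda$ if, given the centers outside a bounded region, those inside form a Poisson process of intensity $\lambda$ conditioned on the whole being a packing.

The closest earlier work is that of Bowen, Michelen and Perkins \cite{BMP}. They prove that there are several Gibbs measures at high activity when $r$ is large, or is close to one of the \emph{tight} radii $r_7<r_8<\cdots$. Here $2r_m$ is the side of the equilateral triangle with angles $2\pi/m$. They distinguish two isometry-invariant measures by their densities. Their theorem does not cover small radii, and does not assert the existence of a periodic state.

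\begin{theorem}\label{main}
For every $r>0$ there is a $\lambda_0$ with the following property. For every $\lambda\ge\lambda_0$ and every cocompact lattice $\Gamma_0\subset G$, there is a Gibbs measure of radius $r$ and activity $\lambda$ whose stabilizer in $G$ is a cocompact lattice commensurable with $\Gamma_0$.
\end{theorem}

Thus at every radius the continuous symmetry breaks down to a discrete one. Since there are uncountably many commensurability classes, there are uncountably many pairwise noncongruent crystals at each large activity.

Just below a tight radius we can also say where the disks are. Let $P_m$ be the vertex set of the regular tiling by triangles with angles $2\pi/m$.

\begin{theorem}\label{tight}
Let $m\ge7$ and $\eps>0$. For all $r<r_m$ close enough to $r_m$, and all $\lambda$ large enough in terms of $r$, there is a Gibbs measure, invariant under a cocompact lattice, in which each point of $P_m$ has a center within distance $\eps$ with probability at least $1-\eps$.
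\end{theorem}

We obtain the crystals by running a local resampling dynamics from a nearly densest periodic packing. The difficulty is to show that the dynamics does not restore the full symmetry. If it always did, we could pass to a limit and get a densest invariant packing which is approximable by local rules. For tight radii \cite{BMP} excludes local constructions by an entropy argument on a free group, using the explicit form of the densest packing. For general $r$ we have no description of the densest packings. We show instead that such a packing would carry an equilibrium stress on its contacts (Section \ref{stresses}), and that a stress makes it too rigid to satisfy an entropy inequality (Section \ref{shearing}).

\section{Measures on packings}

\subsection{Density}

We write $|A|$ for area and $B_s$ for the disk of radius $s$ about an origin $0\in\H$. The letters $c,C$ denote positive constants depending only on $r$. A \emph{surface group} is a torsion-free cocompact lattice in $G$. The \emph{density} of a measure invariant under $G$, or under a lattice, is its mean number of centers per unit area. For a fixed group it is a continuous function of the measure.

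Following \cite{BR}, let $\rho^*=\rho^*(r)$ be the largest density of a $G$-invariant measure. Bowen \cite{B1} proved that $\rho^*$ is continuous in $r$, and that it is the supremum of the densities of packings invariant under lattices.

\begin{lemma}\label{density}
There are packings invariant under surface groups, with minimal distance greater than $2r$, whose densities are arbitrarily close to $\rho^*(r)$. The function $\rho^*$ is strictly decreasing.
\end{lemma}

\begin{proof}
Apply Bowen's theorems at a slightly larger radius and pass to a torsion-free subgroup. If the quotient has cusps, open them to short boundary geodesics and take the double. This keeps the density, and distorts the compact part containing the disks as little as we like.

Now let $r'>r$, $\theta=r/r'$ and $R=2r/(1-\theta)$. Take a packing of radius $r'$ on a closed surface. By residual finiteness we may assume that the injectivity radius exceeds $2R$. Choose a maximal $2R$-separated set $Z$ avoiding the centers. Within distance $R$ of each $z\in Z$, push the centers radially by $s\mapsto 2r+\theta s$. The inverse map extends to a $\theta^{-1}$-Lipschitz map of the surface, so the pushed centers together with $Z$ form a packing of radius $r$. Hence $\rho^*(r)\ge\rho^*(r')+1/|B_{2R}|$.
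\end{proof}

We will twice use the following consequence of the compactness of normalized quasiconformal maps.
\begin{itemize}
\item[(Q)] Given $R$ and $\eps$, if $K$ is close enough to $1$ then on each disk of radius $R$ every $K$-quasiconformal homeomorphism of $\H$ is within $\eps$ of an isometry.
\end{itemize}

\subsection{Dynamics}

Let $\Gamma$ be a surface group, and put independent uniform variables $U_\gamma$ at the points $\gamma0$, $\gamma\in\Gamma$. A random packing, or its law, is \emph{$\Gamma$-local} if it is a $\Gamma$-equivariant function of these variables and, for some $R$, its restriction to any set depends only on the variables within distance $R$ of that set.

The next lemma is a version of Holley's free energy argument \cite{Ho}. As in \cite{Sh,BMP}, we carry it out on finite quotients.

\begin{lemma}\label{gibbs}
Let $\Gamma$ be a surface group whose nontrivial elements move all points by more than $4r$. Let $P_0$ be a $\Gamma$-invariant packing with density $\rho_0$ and minimal distance at least $2r+2b$, where $b>0$. For each $\lambda>1$ there is a Gibbs measure which is a limit of $\Gamma$-local measures, all of density at least
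\be\label{lower}\rho_0-\frac{1-\rho_0\log|B_b|}{\log\lambda}.\ee
\end{lemma}

\begin{proof}
Move the points of $P_0$ independently to uniform points within distance $b$, and call the resulting law $\nu_0$. Cut a fundamental domain into sets $A_1,\dots,A_N$ of diameter less than $2r$. At step $t\equiv i\pmod N$, resample the packing in each $\gamma A_i$ from its Gibbs conditional law. These sets are more than $2r$ apart, so this can be done independently. The law $\nu_t$ after $t$ steps is $\Gamma$-local.

Run the same process on a finite normal cover of $\Gamma\backslash\H$, of area $V$, obtaining laws $\bar\nu_t$. Let $\pi$ be the Poisson process of intensity $\lambda$ on the cover, and let $D_t=D(\bar\nu_t\|\pi)$ be the relative entropy. By direct computation and the chain rule,
$$D_0=\lambda V-\rho_0V\log(\lambda|B_b|),\qquad D_{t-1}-D_t=D(\bar\nu_{t-1}\|\bar\nu_t)\ge0.$$
Apply the inequality $D_t\ge\bar\nu_t(h)-\log\pi(e^h)$ with $h=-\#P\log\lambda$. If $\bar\nu_t$ has density $\rho_t$, this gives $D_t\ge(\lambda-1-\rho_t\log\lambda)V$. So $\rho_t$ is at least (\ref{lower}). For fixed $t$ and a fixed disk $W$, the laws $\nu_t$ and $\bar\nu_t$ agree in $W$ once the injectivity radius of the cover is large. Thus (\ref{lower}) also bounds the density of $\nu_t$.

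The cover contains at least $c_WV$ translates of $W$ by $\Gamma$, no two of which meet the same set $\gamma A_i$. Under $\bar\nu_t$ the packings in these translates are independent, given the packing outside the sets just resampled. That outside packing has the same law under $\bar\nu_{t-1}$. Relative entropy with respect to a product measure is superadditive, so for large injectivity radius
$$D_{t-1}-D_t\ge c_WV\,D(\nu_{t-1}|_W\,\|\,\nu_t|_W).$$
Since $D_t\ge0$ and $D_0/V$ is constant, the entropies on the right are summable in $t$. By Pinsker's inequality the total variation distance between $\nu_{t-1}|_W$ and $\nu_t|_W$ tends to $0$.

A measure is Gibbs if and only if
\be\label{gnz}\E\sum_{x\in P}h(x,P\setminus\{x\})=\lambda\,\E\int_{d(x,P)\ge2r}h(x,P)\,dx\ee
for all continuous $h$ which have compact support in $x$ and depend on $P$ in a bounded set \cite{NZ}. When $t\equiv i$, the law $\nu_t$ satisfies (\ref{gnz}) with $h$ replaced by $h1_{\{x\in\Gamma A_i\}}$. Summing over $i$ and using the total variation bound, we see that $\nu_t$ satisfies (\ref{gnz}) up to an error tending to $0$. Both sides are expectations of continuous functions on $\Omega$, because $\{x:d(x,P)=2r\}$ has area zero. So every limit point of the $\nu_t$ is Gibbs.
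\end{proof}

\subsection{Fluids}

Call a measure $\mu$ on $\Omega$ a \emph{fluid} if there are surface groups $\Gamma_j$ and $\Gamma_j$-local measures $\nu_j$ such that $g\nu_j\to\mu$ uniformly in $g\in G$. The fluids form a compact set of $G$-invariant measures. For fixed $\Gamma$, a $G$-invariant limit of $\Gamma$-local measures is a fluid, since $G/\Gamma$ is compact. The main work of the paper is to prove

\begin{theorem}\label{gap}
For every $r>0$, no fluid has density $\rho^*(r)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{gap} and compactness there is an $\eps>0$ such that all fluids have density at most $\rho^*-2\eps$. By Lemma \ref{density} some closed surface $S_0$ carries a packing of density $\rho_0>\rho^*-\eps$ whose lift has minimal distance at least $2r+3b$, with $b>0$. Choose $\lambda_0>1$ so that (\ref{lower}) exceeds $\rho^*-2\eps$ for $\lambda\ge\lambda_0$.

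By the theorem of Kahn and Markovi\'c \cite{KM}, for every $K>1$ any two closed hyperbolic surfaces have finite covers which are $K$-quasiconformally homeomorphic. So $\Gamma_0$ has a surface subgroup $\Gamma$ of finite index for which $\Gamma\backslash\H$ is such an image of a cover of $S_0$. Homeomorphic closed hyperbolic surfaces have the same area. By (Q), for $K$ near $1$ we obtain a $\Gamma$-invariant packing of density $\rho_0$ and minimal distance at least $2r+2b$.

After passing to a further subgroup of finite index we may apply Lemma \ref{gibbs}. The resulting Gibbs measure is too dense to be a fluid, so it is not $G$-invariant. Its stabilizer is a proper closed subgroup of $G$ containing $\Gamma$. The Lie algebra of the stabilizer is invariant under the adjoint action of $\Gamma$, which is irreducible, and so it is zero. The stabilizer is therefore discrete, and contains $\Gamma$ with finite index.
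\end{proof}

The first property of fluids that we need is a continuous analogue of the spectral bound for factors of independent variables in \cite{LN}. A function $f(x)=f(x,P)$ is \emph{equivariant} if $f(gx,gP)=f(x,P)$ for all $g\in G$. Under an invariant measure we write $\E f$ for $\E f(0)$.

\begin{lemma}\label{poincare}
A fluid is ergodic under $G$. For every equivariant $f$ which is locally Lipschitz in $x$ and has $\E f^2<\infty$, it satisfies
\be\label{poin}\Var f\le4\,\E|\nabla f|^2.\ee
\end{lemma}

\begin{proof}
The operator $\mathcal A_s$ of averaging over circles of radius $s$ has norm
$$\varphi(s)=\frac1{2\pi}\int_0^{2\pi}(\cosh s+\sinh s\cos\theta)^{-1/2}\,d\theta=1-\frac{s^2}{16}+O(s^4)$$
on $L^2(\H)$. Suppose first that $f(0,\cdot)$ is continuous and depends on $P$ in a bounded set, and that $P$ is $\Gamma$-local. Reveal the $U_\gamma$ in the order given by independent uniform times. Let $M_\gamma(x)$ be the change in the conditional expectation of $f(x)$ when $U_\gamma$ is revealed. Then $M_1$ has compact support, and
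$$\Cov(f(x),f(y))=\sum_\gamma\E\,M_\gamma(x)M_\gamma(y)=\sum_\gamma\E\,M_1(\gamma x)M_1(\gamma y).$$
Average over the $y$ at distance $s$ from $x$, and integrate $x$ over $\Gamma\backslash\H$. The result is
$$\E\int_\H M_1\,\mathcal A_sM_1\le\varphi(s)\,\E\int_\H M_1^2=\varphi(s)\int_{\Gamma\backslash\H}\Var f(x)\,dx.$$
In the limit a fluid satisfies $\Cov(f(x),f(y))\le\varphi(s)\Var f$ when $d(x,y)=s$. By approximation this holds for all equivariant $f$ in $L^2$. Applied to the indicator of an invariant event it gives ergodicity. For locally Lipschitz $f$ it gives
$$2(1-\varphi(s))\Var f\le\E(f(x)-f(y))^2\le\tfrac12s^2\,\E|\nabla f|^2,$$
where the factor $\frac12$ comes from rotation invariance. Let $s\to0$.
\end{proof}

\section{Stresses}\label{stresses}

In this section and the next we suppose that $\mu$ is a fluid of density $\rho^*$, and that $P$ is a sample of $\mu$.

For finite jammed packings, the existence of a stress on the contacts is a classical consequence of linear programming duality \cite{Co}. Our stresses will be the bending of a piecewise linear function, as in the hyperbolic Maxwell--Cremona correspondence \cite{FP,La}. For an infinite packing duality gives only approximate stresses, which might concentrate on rarer and rarer sets. The sharp constant in (\ref{poin}) is what prevents this.

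\subsection{Triangles}

Almost surely every point of $\H$ is within $2r$ of a center. Otherwise we could raise the density by adding those points of an independent Poisson process which are more than $2r$ from $P$ and from each other. So the Delaunay cells of $P$ are convex polygons inscribed in circles of radius at most $2r$. Join the centroid of each cell to its corners. This gives an equivariant triangulation of $\H$. Its triangles belong to a fixed compact family of nondegenerate triangles, and its vertex degrees are at most some $q=q(r)$.

Fix $\eta_0>0$ with $\cosh^2(r+\eta_0/2)<\cosh2r$. If two centers are at distance at most $2r+\eta_0$, the closed disk having them as a diameter contains no other center, so they are joined by an edge. A \emph{contact} is an edge of length exactly $2r$ between two centers.

For an equivariant function $h$ on vertices, edges or triangles, let $\av h$ be its expected sum per unit area. We use freely the mass transport principle \cite{BS}: under an equivariant transport, the mass sent and the mass received per unit area are equal.

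Consider the angle sum $\Theta_v$ at a vertex $v$ as a function of the edge lengths $\ell_e$. For a function $\psi$ on vertices put
$$(J\psi)_e=\sum_v\psi(v)\frac{\partial\Theta_v}{\partial\ell_e}.$$
This has a geometric meaning. View $\H$ as the hyperboloid in $\R^{2,1}$, and extend $\psi$ to each triangle as the restriction of a linear function. The extension is continuous, and it is nonnegative if $\psi$ is. Inside the triangles $\Delta\psi=2\psi$, and $\psi''=\psi$ along geodesics.

Take a triangle with vertices $v_i$, angles $\theta_i$, opposite sides $\ell_i$, and altitude $h$ from $v_1$. Differentiating the law of cosines gives
$$\frac{\partial\theta_1}{\partial\ell_1}=\frac1{\sinh h},\quad
\frac{\partial\theta_2}{\partial\ell_1}=-\frac{\sinh\ell_2\cos\theta_3}{\sinh\ell_1\sinh h},\quad
\frac{\partial\theta_3}{\partial\ell_1}=-\frac{\sinh\ell_3\cos\theta_2}{\sinh\ell_1\sinh h}.$$
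If $\mathbf n$ is the inward unit normal to the side $v_2v_3$, then dropping the altitude gives
$$v_1=\mathbf n\sinh h+\frac{v_2\sinh\ell_2\cos\theta_3+v_3\sinh\ell_3\cos\theta_2}{\sinh\ell_1}.$$
Hence $\sum_iv_i\,\partial\theta_i/\partial\ell_1=\mathbf n$. So $(J\psi)_e$ is the sum of the inward normal derivatives of $\psi$ in the two triangles at $e$. Along a geodesic crossing $e$ at angle $\theta$, the derivative $\psi'$ jumps by $(J\psi)_e\sin\theta$.

\subsection{Approximate stresses}

\begin{lemma}\label{approx}
Let $0<\eta<\eta_0$, and call an edge short if it joins two centers at distance at most $2r+\eta$. There are equivariant functions $\psi\ge0$ on vertices and $w\ge0$ on edges, with $w$ supported on short edges, such that $\av\psi=1$ and $\av{|w+J\psi|}\le\eta$.
\end{lemma}

\begin{proof}
Consider the convex set of functions $w+J\psi$, where $\psi,w\ge0$, $w$ is supported on short edges, and $\av\psi+\av w=1$. Suppose that its $L^1$ closure contains $0$. Since $\av{|J\psi|}\le C\av\psi$, its elements near $0$ have $\av\psi\ge c$, and we are done after rescaling.

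Otherwise the Hahn--Banach theorem gives a bounded equivariant function $u$ on edges with $\av{u(w+J\psi)}\ge\av\psi+\av w$ for all such $\psi,w$. By mass transport this means that
$$u_e\ge1\ \text{ on short edges},\qquad\sum_eu_e\frac{\partial\Theta_v}{\partial\ell_e}\ge1\ \text{ at all vertices}.$$
We use $u$ to enlarge the disks without changing their density.

Give the edges the lengths $\ell_e+tu_e$, for a small nonrandom $t>0$. The hyperbolic triangles with these sides form a complete, simply connected surface $S$ whose cone angles exceed $2\pi$. So $S$ is CAT$(-1)$, and its edges are shortest paths. Also $S$ is $(1+O(t))$-bi-Lipschitz to $\H$. In $S$ the ends of a short edge are at distance at least $2r+t$, and other pairs of centers are at distance at least $(2r+\eta)/(1+O(t))$. Thus the centers are $2r'$-separated for some nonrandom $r'>r$.

Being quasiconformal to $\H$, the surface $S$ has a conformal map onto $\H$, unique up to $G$. In this coordinate its metric has curvature $-1$ except at isolated zeros. By Ahlfors' form of the Schwarz lemma \cite{Ah}, the conformal map does not decrease distances. So the centers go to a packing $P'$ of radius $r'$. The composite $\H\to S\to\H$ is $(1+O(t))$-quasiconformal. By (Q), for small $t$ we can replace the image of each triangle $T$ by the geodesic triangle $T'$ with the same vertices, and still have a triangulation of $\H$. Indeed the straightened map is a uniformly bi-Lipschitz embedding on each vertex star, hence a covering.

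It remains to choose an origin for $P'$. Normalize Haar measure so that $\{g:g0\in A\}$ has measure $|A|$. For a function $h\ge0$ on $\Omega$ put
$$\mu'(h)=\av{m_h},\qquad m_h(T)=\int_G1_{\{g0\in T'\}}\,h(g^{-1}P')\,dg.$$
This does not depend on the choice of conformal map. Given $k\in G$, send from $T_1$ to $T_2$ the mass
$$\int_G1_{\{g0\in T_1',\ gk0\in T_2'\}}\,h(g^{-1}P')\,dg.$$
As $G$ is unimodular, the mass transport principle shows that $\mu'$ is invariant under $k$. By Gauss--Bonnet, $\av{|T'|}$ and $\av{|T|}=1$ both equal $\pi$ times the density of triangles minus $2\pi$ times the density of vertices. So $\mu'$ is a probability measure. Finally, distribute the area of the disk of radius $r$ about each center among the triangles it meets. This shows that $\mu'(d(0,P)<r)=\rho^*(r)|B_r|$. Thus $\mu'$ has density $\rho^*(r)$ and radius $r'>r$, contradicting Lemma \ref{density}.
\end{proof}

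\subsection{Passing to the limit}

\begin{lemma}\label{spread}
For all small $\eta$, the function $\psi$ of Lemma \ref{approx}, extended to $\H$, satisfies $\E\sqrt\psi\ge c$.
\end{lemma}

\begin{proof}
We first show that $|\nabla\psi|\le\psi$ holds approximately. Let $y(s)$ be the value of $\psi$ along a fixed geodesic ray from $0$. Suppose the ray crosses the edges $e$ at times $s_e$, and put
$$N=\sum_e\exp(-s_e)\,|w+J\psi|_e.$$
Then $\E N\le C\eta$. The function $e^{-s}(y+y')$ is constant between crossings. Since $J\psi\le|w+J\psi|$, it never exceeds $y(0)+y'(0)+N$. If this number were negative then $y$ would eventually be negative. So $-y'(0)\le y(0)+N$. Using finitely many directions we get, for any $\delta\in(0,1)$,
$$|\nabla\psi|\le(1+\delta)\psi+N_\delta\ \text{ at the origin},\qquad N_\delta\ge0,\quad\E N_\delta\le C_\delta\eta.$$

We next modify $\psi$ so that we can divide by it. Put
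$$\hat\psi(v)=\sum_{v'}(2q)^{-\mathrm{dist}(v,v')}\psi(v'),$$
using graph distance. Then $\av{\hat\psi}\le2$, and the values of $\hat\psi$ at neighbors are within a factor $2q$. After extension to $\H$ we therefore have $\psi\le\hat\psi$ and $|\nabla\psi|+|\nabla\hat\psi|\le C\hat\psi$. The function $\Psi=\psi+\delta\hat\psi$ is either positive or identically zero, and in the latter case we read the quotients below as zero. It satisfies
$$|\nabla\Psi|\le\Psi+C\delta\hat\psi+N_\delta,\qquad\delta\hat\psi\le\Psi,\qquad|\nabla\Psi|\le C\Psi/\delta.$$
The first bound gives $|\nabla\Psi|^2\le(\Psi+C\delta\hat\psi)^2+2N_\delta|\nabla\Psi|$. With the other two we obtain
\be\label{grad}|\nabla\Psi|^2/\Psi\le\Psi+Z,\qquad Z\ge0,\quad\E Z\le C\delta+C_\delta\eta.\ee

So $\sqrt\Psi$ has Rayleigh quotient at most about $1/4$. We lower it by a definite amount with a perturbation inside the triangles. Place a fixed small radial bump at the incenter of each triangle. This defines a smooth equivariant function $\chi$, vanishing near the edges, which we can choose with $0\le\chi\le1$ and $|\nabla\chi|^2\le C\chi$. For $0<t\le1$ let $f=\sqrt{\Psi(1+t\chi)}$. Then
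$$4|\nabla f|^2=(1+t\chi)\frac{|\nabla\Psi|^2}{\Psi}+2t\,\nabla\Psi\cdot\nabla\chi+\frac{t^2\Psi|\nabla\chi|^2}{1+t\chi}.$$
Integrating by parts in each triangle, where $\Delta\Psi=2\Psi$, gives $\E\,\nabla\Psi\cdot\nabla\chi=-2\E\chi\Psi$. Hence by (\ref{grad}),
$$4\E|\nabla f|^2\le\E f^2+2\E Z-(4t-Ct^2)\E\chi\Psi.$$
In each triangle $\int\chi\Psi$ is at least $c$ times the sum of the values of $\psi$ at the vertices, so $\E\chi\Psi\ge c$. Fix $t$ small, depending only on $r$. Then (\ref{poin}) gives
$$(\E f)^2\ge c-2\E Z.$$
On the other hand $\E f\le\sqrt2\,\E\sqrt\psi+C\sqrt\delta$. Choose $\delta$ small, and then $\eta$ small.
\end{proof}

\begin{theorem}\label{stress}
There is an equivariant function $\psi\ge0$ on vertices, with $\av\psi\le1$, such that $w=-J\psi$ is nonnegative and supported on contacts. Any fixed geodesic almost surely crosses transversally a contact with $w>0$.
\end{theorem}

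\begin{proof}
Take $\psi_j,w_j$ from Lemma \ref{approx} with $\eta=2^{-j}$, for large $j$. Then $w_j+J\psi_j\to0$ almost everywhere. By Koml\'os' theorem \cite{Ko}, a sequence bounded in $L^1$ has a subsequence whose Ces\`aro means converge almost everywhere. Let $\psi$ be such a limit of the $\psi_j$. The corresponding means of the $w_j$ converge to $w=-J\psi$, which is thus nonnegative and supported on contacts. Fatou's lemma gives $\av\psi\le1$.

By concavity the Ces\`aro means satisfy the bound of Lemma \ref{spread}. Their square roots are bounded in $L^2$, so $\E\sqrt\psi\ge c$. If $w$ were almost surely zero, we would have $\psi(s)+\psi(-s)=2\psi(0)\cosh s$ along a geodesic, and taking expectations would give $\E\psi=0$. So $w\not\equiv0$ with positive probability.

By invariance and Fubini's theorem, a fixed geodesic crosses a contact with $w>0$ with positive probability. This event is invariant under translation along the geodesic. By Moore's theorem \cite{Mo} these translations are ergodic in any ergodic probability-preserving action of $G$, so the probability is one.
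\end{proof}

\section{Shearing}\label{shearing}

We now lay an independent random ideal triangulation over the packing. We will see that a coarse record of the contacts determines the shape of this triangulation exactly, and that for a fluid the record has too little entropy to do so.

\subsection{Ideal triangles}

Tilings made by gluing polygons along a tree with independent edge lengths, and their resampling conditional on part of the data, appear in Kenyon \cite{Ke}. We use both devices, with Penner's decorated ideal triangles \cite{Pe} as the polygons.

Call the edges of the Farey tessellation \emph{lines}, and let $a$ assign a label $a_l\in[-1,2]$ to each line. Each ideal triangle has a unique triple of horocycles at its vertices whose signed distances along the sides are the labels. The horocyclic arc in the corner between sides $l_1,l_2$ and opposite $l_3$ has length
\be\label{corner}\exp\big((a_{l_3}-a_{l_1}-a_{l_2})/2\big).\ee
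Reglue the triangles so that the horocycles match, and call the resulting surface $\H_a$. The shear along a line is the logarithm of the ratio of the two arcs next to it at one end. It is thus a linear function of $a$.

A point inside a Farey triangle is a point of every $\H_a$. Each $\H_a$ is isometric to $\H$, and for any two labelings the distances satisfy
\be\label{coarse}d_{a'}(x,y)\le C\,d_a(x,y)+C.\ee
To see this, cut each triangle along horocycles a large fixed distance beyond the given ones. The central hexagons form a compact family. Map them to one another by uniformly bi-Lipschitz maps with constant speed on the sides. Map the spikes by horizontal scaling in the upper half plane, with the given horocycle at height one. These maps fit together to a uniformly bi-Lipschitz homeomorphism $\H_a\to\H_{a'}$, which moves points a bounded distance within their triangles. This proves (\ref{coarse}), and taking $a'=0$ shows that $\H_a$ is complete.

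Fix $n$. Let the labels be independent and uniform on $\{1/n,2/n,\dots,1\}$, and independent of $P$. Carry $P$ to $\H_a$ by an orientation-preserving isometry depending only on $a$. Since $\mu$ is invariant, the law of the pair $(a,P)$ does not depend on the isometry. It is therefore invariant under the level two congruence subgroup $\Lambda\subset\mathrm{PSL}_2(\mathbb Z)$, acting on the Farey tessellation. This group is free on two generators $s_1,s_2$. It has three orbits of lines. It has a fundamental quadrilateral $Q$, made of two triangles, whose translates are adjacent according to the Cayley tree.

Cut the two triangles of $Q$ into \emph{cells} of diameter less than $2r$, with boundaries of area zero, using horocyclic slices of fixed thickness in the spikes. Extend this partition by $\Lambda$. The \emph{depth} of a cell is the integer part of its distance from the orbit $\Lambda0$ in the Farey plane. There are at most $C$ cells of depth $k$ in $Q$, each of area at most $Ce^{-k}$. By (\ref{coarse}), at most $Ce^k$ cells come within $2r+1$ of a given cell of depth $k$ for some labeling.

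For distinct cells $A,A'$ and $0\le\tau\le1$, let $\xi^\tau_{A,A'}$ be the indicator that they contain centers at distance at most $2r+\tau$ in $\H_a$. If $A$ has depth $k$, the vector $(\xi^\tau_{A,A'})_{A'}$ is nonzero with probability at most $Ce^{-k}$. It has at most $C$ nonzero entries, among $Ce^k$ possible places. Its entropy is therefore at most $C(k+1)e^{-k}$. Summing over cells,
\be\label{H0}H\big((\xi^\tau_{A,A'})_{A\subset Q,\,A'}\big)\le H_0,\ee
where $H_0<\infty$ depends on $r$ but not on $n$ or $\tau$.

\subsection{Rigidity}

\begin{theorem}\label{rigid}
The labeling $a$ is almost surely a function of $\xi^0$.
\end{theorem}

\begin{proof}
Let $(a',P')$ be a second sample with the same $\xi^0$, conditionally independent of $(a,P)$ given $\xi^0$. The joint law is $\Lambda$-invariant. It suffices to show that $a=a'$.

Put $a^t=(1-t)a+ta'$. A center of $P$ which has a contact shares its cell with a unique center of $P'$. As $t$ goes from $0$ to $1$, move the first to the second at constant speed along the geodesic in their ideal triangle. Keep the other vertices of the triangulation of $P$ fixed in their ideal triangles. For an edge $e$ of this triangulation, let $\ell_e(t)$ be the distance between its ends in $\H_{a^t}$.

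The function $\ell_e$ is convex. This is the convexity of length in shear coordinates \cite{BBFS,Th}, and we recall the argument because we need the case of equality. The segments at times $0$ and $1$ cross the same finite sequence of lines. Each crossing point has a copy on the side of each of the two adjacent ideal triangles. Move each copy at constant speed along its side, from its position at time $0$ to its position at time $1$. Since the shears are affine in $t$, the two copies remain glued in $\H_{a^t}$. We get a broken path of length at least $\ell_e(t)$, with equality at $t=0,1$. Each of its pieces joins two points moving geodesically in a fixed triangle. If a piece has length $d$, and the velocities of its ends have normal components $\alpha,\beta$, then
\be\label{second}d''=\frac{(\alpha^2+\beta^2)\cosh d-2\alpha\beta}{\sinh d}\ge0.\ee
So $\ell_e$ lies below its chord. The same argument applies on any subinterval, which proves convexity. If $\ell_e$ is constant, then so is the length of the broken path, and (\ref{second}) gives $\alpha=\beta=0$ for every piece. As the crossings are transverse, neither copy of a crossing point moves. In this case the shears of $a$ and $a'$ agree on all the lines crossed by $e$.

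The derivatives $\dot\ell_e=\ell_e'(0)$ are uniformly bounded. The motion of the ends contributes at most $4r$. With the ends held fixed, the length is a convex function of $t\in[-1,1]$, which lies between $0$ and $C$ by (\ref{coarse}). Its derivative at $0$ is then at most $C$ in absolute value.

For each vertex $v$ and all small enough $t$, the geodesic triangles around $v$ still fit together in $\H_{a^t}$, with angle sum $2\pi$. So $\sum_e\dot\ell_e\,\partial\Theta_v/\partial\ell_e=0$. Take $\psi$ and $w$ from Theorem \ref{stress}, and assign each edge to the translate of $Q$ containing its midpoint. Since $\av\psi<\infty$ and $\dot\ell$ is bounded, the mass transport principle for $\Lambda$ gives
$$\E\sum_{e\in Q}w_e\dot\ell_e=-\E\sum_{v\in Q}\psi(v)\sum_e\dot\ell_e\frac{\partial\Theta_v}{\partial\ell_e}=0.$$
If $e$ is a contact then $\ell_e(0)=\ell_e(1)=2r$, because the two samples have the same $\xi^0$. By convexity $\dot\ell_e\le0$, with equality only if $\ell_e$ is constant. Hence $\ell_e$ is constant whenever $w_e>0$. By Theorem \ref{stress} and the independence of $a$ and $P$, every line is crossed by such an edge. So $a$ and $a'$ have the same shears.

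It follows that around each ideal vertex the arcs (\ref{corner}) for $a$ and for $a'$ are proportional. By the law of large numbers, the mean of their logarithms over consecutive corners converges to $-\frac12\E a_l$ for both labelings. So the arcs are equal, and they determine the labels.
\end{proof}

\subsection{Entropy}

Let $W=(W_g)_{g\in\Lambda}$ be a stationary process with finitely many values. Put
$$F(W)=H(W_1,W_{s_1})+H(W_1,W_{s_2})-3H(W_1),$$
and define $F(W\,|\,Y)$ in the same way with conditional entropies. Let $W^{(k)}$ be the block process $W^{(k)}_g=(W_{gh})_{|h|\le k}$, where $|h|$ is word length. Bowen \cite{B2} proved that
$$\mathsf f(W)=\inf_{k\ge0}F(W^{(k)})$$
has the same value for any two such processes which are equivariant functions of one another. Note that $\mathsf f(W)\le F(W)\le H(W_1)$.

Fix a finite set $I$ of pairs of cells $(A,A')$ with $A\subset Q$. Fix $\tau\in(0,1)$ such that almost surely no two centers are at distance exactly $2r+\tau$; this excludes only countably many values. Let $X_g=(\xi^\tau_{gA,gA'})_{(A,A')\in I}$.

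The next lemma is the second property of fluids that we need. It is a conditional form of the edge-vertex entropy inequality, which we prove by the method of Cs\'oka, Harangi and Vir\'ag \cite{CHV}.

\begin{lemma}\label{edgevertex}
For every $k$ we have $F(X^{(k)}\,|\,a)\ge0$.
\end{lemma}

\begin{proof}
First replace $\mu$ by a $\Gamma$-local measure $\nu$, as follows. The orientation-preserving locally isometric covering maps $y\colon\H_a\to\Gamma\backslash\H$ form a copy of $\Gamma\backslash G$. Choose $y$ uniformly, put independent variables at the preimages of the point $\Gamma0$, and apply the local rule. We can generate the variables lying in $hQ$ from a uniform variable $V_h$, where the $V_h$ are independent of each other and of $Y=(a,y)$. The construction is $\Lambda$-invariant. Write $Z=X^{(k)}$. By (\ref{coarse}), $Z_1$ is a function of $Y$ and a fixed finite set of the $V_h$.

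Reveal the $V_h$ in the order of independent uniform times. For finite $S\subset\Lambda$, let $i(S)$ be the mutual information between $Z_S$ and $V_1$, given $Y$, the times, and the variables revealed before $V_1$. It is increasing in $S$. By the chain rule and invariance,
$$H(Z_S\,|\,Y)=\sum_{g\in\Lambda}i(gS).$$
The function $i(g)=i(\{g\})$ is nonnegative and finitely supported. A set of $p$ vertices of the $4$-regular tree meets at least $3p$ edges. Applying this to the sets $\{g:i(g)>t\}$ and integrating over $t$, we get
$$\sum_{j=1}^2H(Z_1,Z_{s_j}\,|\,Y)\ge\sum_{j=1}^2\sum_g\max\big(i(g),i(gs_j)\big)\ge3\sum_gi(g)=3H(Z_1\,|\,Y).$$
That is, $F(Z\,|\,a,y)\ge0$.

Now let $\nu$ run through a sequence approximating the fluid $\mu$. Given $(a,y)$, the law of the packing is a translate of $\nu$. The entropies above involve finitely many events, whose boundaries are $\mu$-null by the choice of the cells and of $\tau$. So for each $a$ their probabilities converge to those under $\mu$, uniformly in $y$. The lemma follows by dominated convergence.
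\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
Let $\alpha_1$ be the triple of labels on representatives of the three orbits of lines, and let $\alpha_g$ be its translates. By Theorem \ref{rigid}, $\alpha_1$ is a function of the countably many bits $\xi^0_{A,A'}$. Each of these is the limit of $\xi^\tau_{A,A'}$ as $\tau\downarrow0$. We can therefore choose $I$ and $\tau$ so that some function of the process $X$ equals $\alpha_1$ with probability at least $2/3$.

Let $R_g=*$ if the translate of this function guesses $\alpha_g$ correctly, and $R_g=\alpha_g$ otherwise. The processes $(X,R)$ and $(X,\alpha)$ determine one another. By (\ref{H0}),
\be\label{upper}\mathsf f(X,\alpha)\le H(X_1)+H(R_1)\le H_0+\log2+\tfrac13\log n^3.\ee

For a lower bound, choose $j$ so that all the cells occurring in $I$ lie in quadrilaterals $hQ$ with $|h|\le j$. Let $L_g$ list the labels on the sides and diagonals of the quadrilaterals $ghQ$, $|h|\le j$. Then $W=(X,L)$ has the same value of $\mathsf f$ as $(X,\alpha)$. If $S\subset\Lambda$ is finite and connected, $L_S$ determines the shape of a convex ideal polygon containing all the cells on which $X_S$ depends. Since $\mu$ is invariant, the law of $X_S$ given $a$ depends only on $L_S$. Hence $H(W_S)=H(L_S)+H(X_S\,|\,a)$, and Lemma \ref{edgevertex} gives $F(W^{(k)})\ge F(L^{(k)})$.

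A polygon made of $p$ quadrilaterals contains $4p+1$ lines. A ball of radius $u=k+j$ in the tree has $p=2\cdot3^u-1$ vertices, and the union of two such balls with adjacent centers has $p'=3^{u+1}-1$. So
$$F(L^{(k)})=\big(2(4p'+1)-3(4p+1)\big)\log n=3\log n.$$
Thus $\mathsf f(X,\alpha)\ge3\log n$. Together with (\ref{upper}) this gives $2\log n\le H_0+\log2$, which is false for large $n$.
\end{proof}

For general $r$ the proof does not tell us which observable detects the crystal.
\medskip

\noindent{\bf Question.} Can the measures in Theorem \ref{main} always be chosen so that the one-point density is nonconstant?
\medskip

\noindent{\bf Question.} How does the least area of a fundamental domain of a crystal behave as $r\to0$?

\section{Tight radii}

We now prove Theorem \ref{tight}. We use the theorem of Bowen and Radin \cite{BR} that the densest invariant measure of radius $r_m$ is unique, and is carried by the orbit $GP_m$.

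Fix a surface group $\Gamma$ preserving $P_m$, whose nontrivial elements move all points by more than $4r_m$. Work in the space of packings of radius $r_m/2$, with a fixed metric, and let $\Phi(\nu)$ be the $\nu$-expected distance to $P_m$. As $P_m$ has finitely many $\Gamma$-orbits, it suffices to find $\Gamma$-invariant Gibbs measures with $\Phi$ small. Suppose instead that there are $\eps>0$ and radii $r\uparrow r_m$, each with arbitrarily large activities at which all $\Gamma$-invariant Gibbs measures have $\Phi\ge\eps$.

Run the dynamics of Lemma \ref{gibbs} from $P_m$, with $b=r_m-r$. Choose the activities so large that (\ref{lower}) tends to $\rho^*(r_m)$. The one-point density of $\nu_t$ is always at most $\max(\lambda,1/|B_b|)$. So if the sets $A_i$ are small, a single step is unlikely to change the packing in a given large disk. We can thus arrange that $\sup_t|\Phi(\nu_t)-\Phi(\nu_{t-1})|\to0$ as $r\uparrow r_m$. Also $\Phi(\nu_0)\to0$, whereas $\liminf_t\Phi(\nu_t)\ge\eps$ for each $r$.

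Given $\delta\in(0,\eps)$, we can therefore choose times at which $\Phi\to\delta$ and pass to a limit $\nu^\delta$. This is a $\Gamma$-invariant measure of radius $r_m$ and density $\rho^*(r_m)$, with $\Phi(\nu^\delta)=\delta$. Its average over $G/\Gamma$ is a densest invariant measure, so $\nu^\delta$ is carried by $GP_m$.

The measure $\nu^\delta$ is ergodic under $\Gamma$. Indeed, let $S$ be a finite symmetric generating set of $\Gamma$. Averaging over $S$ has norm $\kappa<1$ on $\ell^2(\Gamma)$, since $\Gamma$ is nonamenable. The proof of Lemma \ref{poincare}, with $\ell^2(\Gamma)$ in place of $L^2(\H)$, gives
$$\frac1{\#S}\sum_{s\in S}\Cov(h,h\circ s)\le\kappa\Var h$$
for every limit of $\Gamma$-local measures and every $h$ in $L^2$. So invariant events are trivial. Since $P_m$ is fixed by $\Gamma$ and $\Phi(\nu^\delta)>0$, it follows that $\nu^\delta$ has no atom at $P_m$.

Now let $\delta\to0$. With probability tending to one, a sample of $\nu^\delta$ has the form $\exp(v)P_m$ for a unique small nonzero $v\in\mathfrak{sl}_2(\R)$. An element $\gamma\in\Gamma$ replaces $v$ by $\mathrm{Ad}_\gamma v$. So any limit of the laws of the direction of $v$ is a $\Gamma$-invariant probability measure on the projective plane $\mathbb P(\mathfrak{sl}_2(\R))$. A point of this plane is a point of $\H$, a point of $\partial\H$, or a geodesic, and each of these determines equivariantly a probability measure on $\partial\H$. Averaging, we get a $\Gamma$-invariant probability measure on $\partial\H$. No such measure exists, and this proves Theorem \ref{tight}.\qed

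\end{document}
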